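\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\def\seq{\subseteq}
\def\inv{^{-1}}
\def\R{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\bone{\boldsymbol{1}}
\def\tr{\operatorname{tr}}
\def\HS{\mathrm{HS}}

\title{An effective Breuillard--Green--Tao Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that if $A$ is a finite $K$-approximate subgroup of an arbitrary group, then $A^4$ contains a coset nilprogression $Q$ of rank and step $K^{O(1)}$ such that $\exp(K^{O(1)})$ left translates of $Q$ cover $A$. This makes the structure theorem of Breuillard, Green, and Tao effective, with bounds of the same shape as those of Green and Ruzsa for abelian groups. As in F{\o}lner's Theorem, one can also arrange that a translate of $Q$ is almost contained in the difference set of a given dense subset of $A$. Consequences include an explicit generalized Margulis lemma and a sharper form of Shalom and Tao's finitary Gromov theorem. The proof uses neither ultraproducts nor the solution of Hilbert's fifth problem. Its main new ingredient is a probability measure that is a Lipschitz function of its own convolution with $A$.
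\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a (discrete) group and let $K\geq 2$. Following \cite{TaoPSE}, a \emph{$K$-approximate subgroup} of $G$ is a finite set $A\seq G$ such that $1\in A=A\inv$ and $A^2$ is covered by at most $K$ left translates of $A$.

The basic examples come from nilpotent groups. Suppose $u_1,\ldots,u_r$ generate a nilpotent group of step at most $s$, and fix real numbers $L_1,\ldots,L_r\geq 0$. Consider the words in $u_1^{\pm1},\ldots,u_r^{\pm 1}$ in which, for each $i$, the letters $u_i^{\pm 1}$ occur at most $L_i$ times in total. The set of values of these words is a \emph{nilprogression} of rank $r$ and step at most $s$. A \emph{coset nilprogression} in $G$ is the preimage of a nilprogression under a quotient map $\Gamma\to\Gamma/H$, where $\Gamma\leq G$ and $H$ is a finite normal subgroup of $\Gamma$.

For a dense subset $C$ of an abelian group, F{\o}lner \cite{Fol} proved that $C-C$ contains all but a null part of a Bohr set. This was extended to countable amenable groups by Beiglb\"{o}ck, Bergelson, and Fish \cite{BBF}, and to all amenable groups by Conant \cite{Con}, whose proof is organized around the stable function $x\mapsto\mu(C\cap xC)$ for an invariant measure $\mu$. When density in a group is weakened to density in an approximate subgroup, progressions take the place of Bohr sets. In the abelian case, Green and Ruzsa \cite{GR} showed that a $K$-approximate subgroup is covered by $\exp(K^{O(1)})$ translates of a coset progression of rank $K^{O(1)}$ inside its fourfold sumset.

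The general case was settled in 2012 by Breuillard, Green, and Tao \cite{BGT}, building on Hrushovski's Stabilizer Theorem and Lie models \cite{Hru}. They proved that for any $K$-approximate subgroup $A$, there is a coset nilprogression in $A^4$ of rank and step $O_K(1)$, and $O_K(1)$ of its left translates cover $A$. Their argument takes an ultraproduct of putative counterexamples and applies the Gleason--Yamabe Theorem \cite{Gle,Yam} to a locally compact quotient. It gives no bound on the number of translates. Explicit bounds have been found under additional hypotheses on $G$, for example for linear groups of bounded dimension \cite{BGTlin,PS} and for nilpotent and residually nilpotent groups \cite{Toi1,Toi2}. As far as we know, no explicit bound was available for arbitrary groups. We prove the following theorem.

\begin{theorem}\label{thm:main}
Let $A$ be a $K$-approximate subgroup of a group $G$, and suppose $C\seq A$ satisfies $|C|\geq |A|/K$. Then there is a coset nilprogression $Q$ in $G$, of rank and step at most $K^{O(1)}$, with the following properties.
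\begin{enumerate}[$(a)$]
\item $A$ is covered by at most $\exp(K^{O(1)})$ left translates of $Q$.
\item $Q\seq CC\inv CC\inv\seq A^4$.
\item There is some $z\in G$ such that $|Qz\backslash CC\inv|\leq |Q|/K$.
\end{enumerate}
\end{theorem}

The implied constants are absolute and can be computed from the proof. With $C=A$, parts $(a)$ and $(b)$ are the Breuillard--Green--Tao Theorem. The bound in $(a)$ matches the one obtained by Tointon \cite{Toi2} for covering by cosets of a finite-by-nilpotent subgroup when $G$ is residually nilpotent. Part $(c)$ is the analogue of F{\o}lner's Theorem. Since $K$ may always be increased, the proportion $1/K$ in $(c)$ can be made as small as desired.

Theorem \ref{thm:main} supplies explicit constants in applications of \cite{BGT}, and we work out two of them. First, there is an absolute $c>0$ such that a group with a finite symmetric generating set $S\ni 1$ is virtually nilpotent as soon as $|S^n|\leq n^{c\log\log n}|S|$ for a single $n$ above an absolute threshold. The finitary Gromov theorem of Shalom and Tao \cite{ST} requires a bound of the form $|S^n|\leq n^{c(\log\log n)^c}$. Second, the generalized Margulis lemma holds with constant $\exp(-K^{O(1)})$ in any metric space where balls of radius $4$ are covered by $K$ balls of radius $1$.

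The main tool is a variational problem. By maximizing a quadratic form, we find a probability measure $\chi$ on $G$ satisfying
\[
\chi=2K\,(R\chi-\lambda)_+,
\]
where $R$ is right convolution with the uniform measure on $A$ and $\lambda>0$. Ordinarily, a group element can move a function much more than it moves a smoothed version of that function. The equation above says that for $\chi$ the loss is at most a factor of $2K$, no matter how small the displacement is. Combining $\chi$ with a spectral projection, we obtain a seminorm on $G$ that grows linearly along the powers of each small element. This is the information that is extracted from the Lie model in \cite{BGT}.

From that point on, our argument is a quantitative version of known ones. We use Gleason's convolution trick \cite{Gle} to obtain a commutator estimate, as in \cite[Section 8]{BGT} and \cite{TaoH5}. We then select generators in order of increasing size, in the spirit of Gromov's short bases \cite{Gro}. Apart from standard facts of linear algebra, the proof is self-contained.

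Section \ref{sec:prelim} fixes notation and records these facts. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Section \ref{sec:remarks} contains the applications, a comparison with the model-theoretic proof, and comments on the bounds.

\section{Preliminaries}\label{sec:prelim}

We write $[g,h]=g\inv h\inv gh$ and $t_+=\max\{t,0\}$. Since $K\geq 2$, the notation $K^{O(1)}$ absorbs absolute constant factors. If $A$ is a $K$-approximate subgroup and $A^2\seq XA$, then $A^m\seq X^{m-1}A$. So $A^m$ is covered by at most $K^{m-1}$ left translates of $A$.

\begin{definition}
A \textbf{seminorm} on a group $G$ is a function $N\colon G\to[0,\infty)$ such that $N(1)=0$, $N(g\inv)=N(g)$, and $N(gh)\leq N(g)+N(h)$ for all $g,h\in G$. We write $B(t)=\{g\in G:N(g)\leq t\}$. Distances and diameters in $G$ refer to the left-invariant pseudometric $d(x,y)=N(x\inv y)$.
\end{definition}

Note that a set of diameter at most $t$ is contained in a left translate of $B(t)$.

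Let $\ell^2(G)$ be the Hilbert space of square-summable real functions on $G$ with respect to counting measure. We identify $g\in G$ with the left translation operator $(gf)(x)=f(g\inv x)$. An undecorated $\|\cdot\|$ is the $\ell^2$-norm of a function or the operator norm of an operator, and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. For $Z\seq G$ we write $f(Z)=\sum_{x\in Z}f(x)$. Multiplication by a bounded function $\theta$ is denoted $M_\theta$, and $\Pi_Z=M_{\bone_Z}$.

If $v$ is a function in $\ell^2(G)$ or a bounded operator on $\ell^2(G)$, then $g\mapsto\|(g-1)v\|$ is a seminorm. Moreover, the identity $g^n-1=n(g-1)+\sum_{i=0}^{n-1}(g^i-1)(g-1)$ gives
\begin{equation}\label{eq:telescope}
n\|(g-1)v\|\leq \|(g^n-1)v\|+n\max_{0\leq i<n}\|(g^i-1)(g-1)v\|.
\end{equation}

The following facts are standard. Part $(a)$ holds because $\|UT\|^2=\|UTT^*U^*\|$, part $(b)$ comes from the singular value decomposition, and part $(c)$ is a volume comparison.

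\begin{fact}\label{fact:linear}
Let $\delta>0$.
\begin{enumerate}[$(a)$]
\item If $T$, $U$, and $D$ are bounded operators with $TT^*\leq D$, then $\|UT\|\leq\|UD^{1/2}\|$.
\item If $T$ has finite rank, then there are orthogonal projections $E$ and $F$, each of rank at most $\|T\|^2_{\HS}/\delta^2$, such that $\|T-ET\|\leq\delta$ and $\|T-TF\|\leq\delta$.
\item The unit ball of an $m$-dimensional real normed space can be partitioned into at most $(1+4/\delta)^m$ sets of diameter at most $\delta$.
\end{enumerate}
\end{fact}

We also need a special case of a theorem of Davis and Kahan \cite{DK}.

\begin{lemma}\label{lem:DK}
Let $D$ be a positive finite rank operator on $\ell^2(G)$ with no eigenvalue in $(t,t+\gamma)$, where $t,\gamma>0$. Let $P$ be its spectral projection for $[t+\gamma,\infty)$. Then $\|(1-P)gP\|\leq\gamma\inv\|gDg\inv-D\|$ for all $g\in G$.
\end{lemma}
\begin{proof}
Set $T=(1-P)gP$. Since $T=TP$, we have $\|TD\|\geq(t+\gamma)\|T\|$. Since $T=(1-P)T$, we have $\|DT\|\leq t\|T\|$. Finally, $TD-DT=(1-P)(gD-Dg)P$ has norm at most $\|gDg\inv-D\|$.
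\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $G$, $K$, $A$, and $C$ as in the theorem. Define operators $R_1$ and $R_2$ on $\ell^2(G)$ by their values on point masses:
\[
R_1\delta_x=\frac{\bone_{xA}}{|A|}\qquad\text{and}\qquad R_2\delta_x=\frac{\bone_{xC\inv}}{|C|}.
\]
Each $R_j$ is an average of right translations. So it has norm at most $1$, commutes with every $g\in G$, and maps probability measures to probability measures. Also $\|R_j\delta_x\|^2\leq K/|A|$. We abbreviate $R_1$ to $R$. Since $A$ is symmetric, $R$ is self-adjoint and $Rf(x)=f(xA)/|A|$.

The proof has four steps.\medskip

\noindent\textbf{Step 1.} Here we construct the measure $\chi$. Set $\ell=\lfloor 6K^2\rfloor$.

\begin{claim}\label{cl:chi}
There is a probability measure $\chi$ on $G$, with support $\Omega$, such that:
\begin{enumerate}[$(i)$]
\item $\chi=2K(R\chi-\lambda)_+$ for some $\lambda>0$;
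\item $1\in\Omega\seq A^\ell$; and
\item $\chi(xA)>1/(2K^2)$ for all $x\in\Omega$.
\end{enumerate}
\end{claim}
\begin{proof}
For a finitely supported probability measure $f$ on $G$, define
\[
\cE(f)=\langle Rf,f\rangle-\frac{1}{2K}\|f\|^2.
\]
This is invariant under left translation of $f$. If $f_0$ is uniform on $A^2$, then $Rf_0=1/|A^2|$ on $A$, and so
\[
\cE(f_0)\geq\frac{|A|}{|A^2|^2}-\frac{1}{2K|A^2|}\geq\frac{1}{2K|A^2|}\geq\frac{1}{2K^2|A|}.
\]

Let $F$ be a finite set containing $A^2$, and let $f$ maximize $\cE$ among probability measures supported in $F$. Set $\lambda=\cE(f)\geq 1/(2K^2|A|)$. Differentiating $\cE((1-s)f+s\delta_x)$ at $s=0$ gives
\begin{equation}\label{eq:EL}
Rf(x)-\frac{1}{2K}f(x)\leq\lambda\qquad\text{for all }x\in F.
\end{equation}
The average of the left side with respect to $f$ is $\lambda$. So equality holds in \eqref{eq:EL} on the support of $f$. In particular, for $x$ in the support,
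\begin{equation}\label{eq:mass}
f(xA)=|A|\,Rf(x)>\lambda|A|\geq\frac{1}{2K^2}.
\end{equation}

Consider the graph on $G$ in which $x$ and $y$ are adjacent if $x\inv y\in A$. The support of $f$ induces a connected subgraph. For otherwise, $f=sf_1+(1-s)f_2$ where $0<s<1$ and $f_1,f_2$ are probability measures supported in $F$ with $\langle Rf_1,f_2\rangle=\langle f_1,f_2\rangle=0$. This would imply
\[
\lambda=s^2\cE(f_1)+(1-s)^2\cE(f_2)\leq (s^2+(1-s)^2)\lambda<\lambda.
\]

Now fix $x_0$ in the support. Suppose the support contains a point at graph distance at least $3k$ from $x_0$. By connectedness, it contains points $x_0,\ldots,x_k$ at distances $0,3,\ldots,3k$ from $x_0$. The sets $x_iA$ are pairwise disjoint, so $k+1<2K^2$ by \eqref{eq:mass}. It follows that the support of $f$ lies in $x_0A^\ell$.

Since $F$ was arbitrary and $\cE$ is translation invariant, a maximizer for $F=A^\ell$ maximizes $\cE$ among all finitely supported probability measures. Let $\chi$ be a left translate of such a maximizer whose support $\Omega$ contains $1$. The preceding argument applies to $\chi$ with any finite $F\supseteq\Omega\cup A^2$. This gives $(ii)$ and $(iii)$. It also shows that \eqref{eq:EL} holds for $\chi$ at every $x\in G$, with equality on $\Omega$, which is $(i)$.
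\end{proof}

We have $g\chi=2K(Rg\chi-\lambda)_+$ for every $g\in G$, and $t\mapsto t_+$ is $1$-Lipschitz. Therefore
\begin{equation}\label{eq:reverse}
\|(g-1)\chi\|\leq 2K\|(g-1)R\chi\|\qquad\text{for all }g\in G.
\end{equation}
Part $(i)$ also gives $\|\chi\|^2\leq\|\chi\|_\infty\leq 2K/|A|$.\medskip

\noindent\textbf{Step 2.} Here we use $\chi$ to construct a seminorm $N$ whose balls are large and which grows linearly along the powers of small elements.

Define $N_1(g)=|A|^{1/2}\|(g-1)\chi\|$, and define $\theta\colon G\to\R$ by $\theta(x)=2K^2\chi(xA^2)$. We record some properties of $\theta$.
\begin{itemize}
\item $0\leq\theta\leq 2K^2$, and $\theta$ is supported in the finite set $W=\Omega A^2$.
\item $\theta(G)=2K^2|A^2|\leq 2K^3|A|$.
\item $\theta\geq 1$ on $\Omega\cup A$. On $\Omega$ this is Claim \ref{cl:chi}$(iii)$. If $x\in A$ then $xA^2\supseteq A$, and $\chi(A)>1/(2K^2)$ since $1\in\Omega$.
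\item $\|g\theta-\theta\|_\infty\leq 2K^2|A^2|^{1/2}\|(g-1)\chi\|\leq 2K^3N_1(g)$, by Cauchy--Schwarz.
\end{itemize}
Consider the positive finite rank operator
\[
D=R_1M_\theta R_1^*+R_2M_\theta R_2^*.
\]
We have $\tr D=\sum_x\theta(x)(\|R_1\delta_x\|^2+\|R_2\delta_x\|^2)\leq 2K^3(1+K)$, and conjugating $D$ by $g$ replaces $\theta$ with $g\theta$. Hence
\[
\|D\|\leq 4K^2,\qquad \tr D\leq 3K^4,\qquad \|gDg\inv-D\|\leq 4K^3N_1(g).
\]

Set $\tau=2^{-9}K^{-4}$ and $\gamma=\tau^2/(4K^4)$. At most $3K^4/\tau$ eigenvalues of $D$ are at least $\tau$, while $[\tau,2\tau]$ contains $\lfloor 4K^4/\tau\rfloor$ disjoint open intervals of length $\gamma$. So one of these intervals, say $(t_0,t_0+\gamma)$, contains no eigenvalue. Let $P$ be the spectral projection of $D$ for $[t_0+\gamma,\infty)$. Then
\begin{equation}\label{eq:P}
P\leq\tau\inv D,\qquad \|(1-P)D^{1/2}\|\leq(2\tau)^{1/2},\qquad \|(1-P)gP\|\leq 4K^3\gamma\inv N_1(g),
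\end{equation}
where the last inequality is from Lemma \ref{lem:DK}. Define $N_2(g)=\|(g-1)P\|$ and
\[
N(g)=16K^3(N_1(g)+N_2(g)).
\]
This is a seminorm on $G$. From now on, balls and distances refer to $N$.

\begin{claim}\label{cl:control}
If $g\in B(1)$ and $j\in\{1,2\}$, then $\|(g-1)R_j\Pi_{\Omega\cup A}\|\leq 1/(4K^2)$.
\end{claim}
\begin{proof}
Since $\theta\geq 1$ on $\Omega\cup A$, we have $R_j\Pi_{\Omega\cup A}R_j^*\leq D$. By Fact \ref{fact:linear}$(a)$ and \eqref{eq:P}, the norm in question is at most
\[
\|(g-1)D^{1/2}\|\leq N_2(g)\|D^{1/2}\|+2\|(1-P)D^{1/2}\|\leq\frac{2K}{16K^3}+\frac{1}{8K^2}.\qedhere
\]
\end{proof}

Let $p=R_2(\bone_C/|C|)$. This is a probability measure with support $CC\inv$, given explicitly by $p(x)=|C\cap xC|/|C|^2$.

\begin{claim}\label{cl:folner}
If $g\in B(1)$, then $p(\{z\in G:gz\notin CC\inv\})\leq 1/K$. In particular, $B(1)\seq CC\inv CC\inv\seq A^4$.
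\end{claim}
\begin{proof}
By Claim \ref{cl:control}, $\|(g-1)p\|\leq |C|^{-1/2}/(4K^2)$. The quantity to be estimated is the sum of $(g-1)p$ over $gCC\inv\backslash CC\inv$. This set has size at most $|A^2|\leq K^2|C|$, so by Cauchy--Schwarz the sum is at most $1/(4K)$. In particular, there is some $z\in CC\inv$ with $gz\in CC\inv$, and thus $g\in CC\inv CC\inv$.
\end{proof}

The next claim is the heart of the proof. Set $\Lambda=4K+64K^4/\gamma=K^{O(1)}$.

\begin{claim}\label{cl:escape}
Suppose $g\in G$, $n\geq 1$, and $g^i\in B(1)$ for all $0\leq i<n$. Then $nN(g)\leq\Lambda N(g^n)$.
\end{claim}
\begin{proof}
Set $f=(g-1)\chi$, which is supported in $\Omega\cup g\Omega$. We can write $f=f'+gf''$, where $f'$ and $f''$ are supported in $\Omega$ and have norm at most $\|f\|$. For $0\leq i<n$,
\[
(g^i-1)Rf=(g^i-1)Rf'+g(g^i-1)Rf''.
\]
By Claim \ref{cl:control} and then \eqref{eq:reverse}, this has norm at most $\|f\|/(2K^2)\leq\|Rf\|/2$. Applying \eqref{eq:telescope} with $v=R\chi$, we obtain $n\|Rf\|\leq 2\|(g^n-1)R\chi\|\leq 2\|(g^n-1)\chi\|$. Another use of \eqref{eq:reverse} yields
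\begin{equation}\label{eq:N1}
nN_1(g)\leq 4KN_1(g^n).
\end{equation}

Next, we have $(g-1)P=P(g-1)P+(1-P)gP$. So for $0\leq i<n$, \eqref{eq:P} gives
\[
\|(g^i-1)(g-1)P\|\leq N_2(g^i)N_2(g)+2\|(1-P)gP\|\leq\tfrac12N_2(g)+8K^3\gamma\inv N_1(g).
\]
Applying \eqref{eq:telescope} with $v=P$, and then \eqref{eq:N1}, we obtain
\[
nN_2(g)\leq 2N_2(g^n)+16K^3\gamma\inv nN_1(g)\leq 2N_2(g^n)+64K^4\gamma\inv N_1(g^n).
\]
Adding \eqref{eq:N1} finishes the proof.
\end{proof}

\begin{claim}\label{cl:cover}
For $0<t\leq 1$, the set $A^4$ can be partitioned into at most $\exp((K/t)^{O(1)})$ sets of diameter at most $t$.
\end{claim}
\begin{proof}
Since $A^4$ is covered by $K^3$ left translates of $A$, it suffices to partition $A$. Recall that $W=\Omega A^2$. By \eqref{eq:reverse} and the bound on $\|\chi\|$, we have $N_1(g)\leq(2K)^{3/2}\|(g-1)R_1\Pi_W\|$. By \eqref{eq:P}, Fact \ref{fact:linear}$(a)$, and the inequality $M_\theta\leq 2K^2\Pi_W$, we have
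\[
N_2(g)^2\leq\tau\inv\|(g-1)D^{1/2}\|^2\leq 2K^2\tau\inv\sum_{j=1}^2\|(g-1)R_j\Pi_W\|^2.
\]
Therefore $d(y,y')\leq K^{O(1)}\max_j\|(y-y')R_j\Pi_W\|$ for all $y,y'\in G$. So, given $0<\delta\leq 1$, it suffices to partition $A$ into $\exp((K/\delta)^{O(1)})$ sets on each of which this maximum is at most $5\delta$.

Let $X$ be a maximal subset of $\Omega$ such that the sets $xA$, for $x\in X$, are pairwise disjoint. Then $|X|\leq 2K^2$ by Claim \ref{cl:chi}$(iii)$, and $\Omega\seq XA^2$ by maximality. So $W\seq XA^4$. For each $x\in X$, the set $Ax$ lies in $A^{\ell+1}$, which is covered by at most $K^\ell$ left translates of $A$. Thus we can partition $A$ into at most $K^{\ell|X|}\leq\exp(K^{O(1)})$ parts such that, for each part $Y$ and each $x\in X$, the set $Yx$ lies in one left translate of $A$.

Fix a part $Y$ and set $Z=YW$. Then $Z$ is covered by $|X|$ left translates of $A^5$, and so $|W|\leq|Z|\leq K^{O(1)}|A|$. Fix $j\in\{1,2\}$. The operators $R_j\Pi_Z$ and $R_j\Pi_W$ have Hilbert--Schmidt norm at most $K^{O(1)}$. By Fact \ref{fact:linear}$(b)$, there are orthogonal projections $E$ and $F$ of rank at most $(K/\delta)^{O(1)}$ such that
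\[
\|(1-E)R_j\Pi_Z\|\leq\delta\qquad\text{and}\qquad\|R_j\Pi_W(1-F)\|\leq\delta.
\]
For $y\in Y$, set $T_y=yR_j\Pi_W=R_j\Pi_Z\,y\,\Pi_W$. These two expressions show that $\|T_y-ET_yF\|\leq 2\delta$. The operators $ET_yF$ lie in the unit ball of a normed space of dimension $(K/\delta)^{O(1)}$. So Fact \ref{fact:linear}$(c)$ gives a partition of $Y$ into $\exp((K/\delta)^{O(1)})$ sets on each of which $\|T_y-T_{y'}\|\leq 5\delta$. Now take the common refinement of the partitions for $j=1$ and $j=2$.
\end{proof}

\noindent\textbf{Step 3.} Here we show that small elements almost commute, and deduce that small balls are uniformly doubling. We use only Claims \ref{cl:escape} and \ref{cl:cover} and the inclusion $B(1)\seq A^4$. The first two claims follow the passage from weak Gleason metrics to Gleason metrics in \cite{TaoH5}, with the cutoff function chosen so that the constants remain polynomial in $K$.

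\begin{claim}\label{cl:conj}
If $g,x\in B(1/4)$, then $N(x\inv gx)\leq 4\Lambda N(g)$.
\end{claim}
\begin{proof}
If $n\geq 1$ and $nN(g)\leq 1/2$, then $x\inv g^ix\in B(1)$ for $0\leq i\leq n$, and so $N(x\inv gx)\leq\Lambda/n$ by Claim \ref{cl:escape}. If $N(g)=0$ then $n$ is arbitrary. Otherwise, take $n=\lfloor 1/(2N(g))\rfloor\geq 1/(4N(g))$.
\end{proof}

\begin{claim}\label{cl:comm}
There is some $1\leq\Lambda_1\leq K^{O(1)}$ such that $N([g,h])\leq\Lambda_1N(g)N(h)$ for all $g,h\in B(1/8)$.
\end{claim}
\begin{proof}
By Claim \ref{cl:cover}, there is some $1\leq J\leq\exp(K^{O(1)})$ with $|B(1/16)|\leq J|B(1/32)|$. Set $\beta=32\log(J+1)\leq K^{O(1)}$, and define
\[
\varphi(x)=\big(e^{\beta(1/16-N(x))}-1\big)_+\qquad\text{and}\qquad\psi(x)=\min\{1,(2-16N(x))_+\}.
\]
Then $\varphi$ is supported in $B(1/16)$ and is at least $J$ on $B(1/32)$. So $\|\varphi\|_1\geq|B(1/16)|$. Set $\tilde\varphi=\varphi+\bone_{B(1/16)}$. Since $|N(h\inv x)-N(x)|\leq N(h)$, the mean value theorem gives
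\[
|\varphi(h\inv x)-\varphi(x)|\leq\beta N(h)(\tilde\varphi(x)+\tilde\varphi(h\inv x)).
\]
Summing over $x$, we obtain
\begin{equation}\label{eq:phi}
\|(h-1)\varphi\|_1\leq 4\beta N(h)\|\varphi\|_1.
\end{equation}
The function $\psi$ equals $1$ on $B(1/16)$, is supported in $B(1/8)$, and satisfies $\|(k-1)\psi\|_\infty\leq 16N(k)$ for all $k\in G$. Let $\Psi=\sum_x\varphi(x)\,x\psi$. Then $\Psi$ is supported in $B(3/16)$, and $\Psi(1)=\|\varphi\|_1$.

Fix $g,h\in B(1/8)$. We have
\[
(g-1)(h-1)\Psi=\sum_x((h-1)\varphi)(x)\cdot x(x\inv gx-1)\psi,
\]
and only points $x\in B(1/4)$ contribute to the sum. By \eqref{eq:phi} and Claim \ref{cl:conj}, the sup norm of this function is at most $256\beta\Lambda N(g)N(h)\Psi(1)$. The same holds with $g$ and $h$ exchanged. Set $k=[g,h]$ and $\xi=512\beta\Lambda N(g)N(h)$. Since $hg(k-1)=(g-1)(h-1)-(h-1)(g-1)$, it follows that
\[
\|(k-1)\Psi\|_\infty\leq\xi\Psi(1).
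\]

Suppose $n\geq 1$ and $n\xi<1$. For $0\leq i\leq n$, we have $\|(k^i-1)\Psi\|_\infty<\Psi(1)$. So $\Psi(k^{-i})\neq 0$, and thus $k^i\in B(1)$. By Claim \ref{cl:escape}, $N(k)\leq\Lambda/n$. If $\xi=0$ this shows $N(k)=0$, and if $0<\xi\leq 1/2$ we can take $n=\lceil 1/\xi\rceil-1\geq 1/(2\xi)$. If $\xi>1/2$ then $N(k)\leq 2N(g)+2N(h)\leq 1/2<\xi$. In every case $N(k)\leq 2\Lambda\xi$. So we may set $\Lambda_1=1024\beta\Lambda^2$.
\end{proof}

Define the \emph{weight} of a word $g_1\cdots g_m$ to be $\sum_iN(g_i)$. Set $\Lambda_2=2\Lambda\Lambda_1$.

\begin{claim}\label{cl:rearrange}
If a word has weight $\omega\leq 1/8$, then permuting its letters moves its value by distance at most $\Lambda_2\omega^2$.
\end{claim}
\begin{proof}
Suppose we exchange adjacent letters $g$ and $h$, and let $x$ and $y$ be the products of the letters before and after them. Then $y,[g,h]\in B(1/4)$, and so by Claims \ref{cl:conj} and \ref{cl:comm},
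\[
d(xhgy,xghy)=N(y\inv[g,h]y)\leq 4\Lambda\Lambda_1N(g)N(h).
\]
Any permutation can be achieved by adjacent exchanges in which each pair of letters is exchanged at most once. Finally, $\sum_{i<j}N(g_i)N(g_j)\leq\omega^2/2$.
\end{proof}

Set $\eta=1/(32\Lambda\Lambda_2)$. By Claim \ref{cl:cover}, there is some $2\leq\Delta\leq\exp(K^{O(1)})$ such that $B(\eta)$ can be partitioned into at most $\Delta$ sets of diameter at most $\eta/(8\Lambda)$.

\begin{claim}\label{cl:doubling}
For $0<s\leq\eta$ and $m\geq 1$, the ball $B(s)$ can be partitioned into at most $\Delta^m$ sets of diameter at most $s/2^m$.
\end{claim}
\begin{proof}
By induction and left invariance, it suffices to treat $m=1$. Set $n=\lfloor\eta/s\rfloor\geq\eta/(2s)$. Partition $B(s)$ according to the part of $B(\eta)$ that contains $g^n$. Suppose $g$ and $h$ are in the same part, so that $N(g^{-n}h^n)\leq\eta/(8\Lambda)$. The word $(g\inv h)^n$ is a permutation of $g^{-n}h^n$ and has weight at most $2\eta$. By Claims \ref{cl:escape} and \ref{cl:rearrange},
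\[
nN(g\inv h)\leq\Lambda N((g\inv h)^n)\leq\Lambda\big(N(g^{-n}h^n)+4\Lambda_2\eta^2\big)\leq\eta/4.
\]
Hence $d(g,h)\leq s/2$.
\end{proof}

\noindent\textbf{Step 4.} Here we find the coset nilprogression $Q$.

Since $\log_2\Delta$ and $\Lambda$ are at most $K^{O(1)}$, we can fix a positive integer $r_0\leq K^{O(1)}$ such that
\begin{equation}\label{eq:r0}
2^{r_0}>\Delta^{m},\qquad\text{where }m=\lceil\log_2(8\Lambda r_0)\rceil.
\end{equation}
Set $\sigma=\eta/r_0^2$. We work in the finite set $B(\sigma)$.

Suppose $u_1,\ldots,u_j\in B(\sigma)$ have positive seminorm. Say that $g\in B(\sigma)$ is \emph{approximated} by $u_1,\ldots,u_j$ if there is a word $w$ in $u_1^{\pm1},\ldots,u_j^{\pm1}$ such that
\begin{itemize}
\item for each $i$, the letters $u_i^{\pm 1}$ occur at most $2N(g)/N(u_i)$ times in $w$, and
\item $N(w\inv g)\leq N(g)/2$.
\end{itemize}
We allow $j=0$, and we allow $w$ to be empty. So elements of seminorm $0$ are always approximated. Now choose $u_1,u_2,\ldots$ recursively, letting $u_{j+1}$ be an element of $B(\sigma)$ of least seminorm among those not approximated by $u_1,\ldots,u_j$. Stop if there is no such element. Note that $0<N(u_1)\leq N(u_2)\leq\cdots$.

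\begin{claim}\label{cl:rank}
The process stops after fewer than $r_0$ elements have been chosen.
\end{claim}
\begin{proof}
Suppose $u_1,\ldots,u_{r_0}$ have been chosen. Let $n_i\geq 1$ be the largest power of $2$ with $n_iN(u_i)\leq\sigma$, so that $n_iN(u_i)>\sigma/2$. If $i<j$, then $n_j$ divides $n_i$ and $n_i/n_j\leq 2N(u_j)/N(u_i)$. For $I\seq\{1,\ldots,r_0\}$, let $v_I=\prod_{i\in I}u_i^{n_i}$, with the factors in increasing order. Then $v_I\in B(r_0\sigma)$.

Fix distinct $I$ and $I'$, and set $\epsilon_i=\bone_{I'}(i)-\bone_I(i)$. Let $j$ be maximal with $\epsilon_j\neq 0$. After exchanging $I$ and $I'$ if necessary, assume $\epsilon_j=1$. Define
\[
g=\Big(\prod_{i<j}u_i^{\epsilon_in_i/n_j}\Big)u_j.
\]
Since $u_j$ is not approximated by $u_1,\ldots,u_{j-1}$, we have $N(g)>N(u_j)/2$, and hence $n_jN(g)>\sigma/4$.

The word defining $g$ has weight at most $r_0\sigma/n_j$, so Claim \ref{cl:escape} applies to $g$ with $n=n_j$. Moreover, $g^{n_j}$ is the value of a permutation of the word $v_I\inv v_{I'}$, which has weight at most $2r_0\sigma\leq 1/8$. By Claim \ref{cl:rearrange} and the choice of $\sigma$,
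\[
\frac{\sigma}{4}<n_jN(g)\leq\Lambda N(g^{n_j})\leq\Lambda\,d(v_I,v_{I'})+4\Lambda\Lambda_2r_0^2\sigma^2=\Lambda\,d(v_I,v_{I'})+\frac{\sigma}{8}.
\]
So $B(r_0\sigma)$ contains $2^{r_0}$ points at pairwise distances greater than $\sigma/(8\Lambda)$. On the other hand, $r_0\sigma\leq\eta$, and so Claim \ref{cl:doubling} partitions $B(r_0\sigma)$ into at most $\Delta^m$ sets of diameter at most $\sigma/(8\Lambda)$. This contradicts \eqref{eq:r0}.
\end{proof}

Let $u_1,\ldots,u_r$ be the chosen elements, where $r<r_0$. Let $H=B(0)$, which is a finite subgroup of $G$. For $0\leq j\leq r$, let $\Gamma_j$ be the group generated by $H$ and $u_1,\ldots,u_j$, and set $\Gamma=\Gamma_r$. By Claim \ref{cl:conj}, $H$ is normal in $\Gamma$.

\begin{claim}\label{cl:expand}
Every $g\in B(\sigma)$ lies in $wH$ for some word $w$ in $u_1^{\pm1},\ldots,u_r^{\pm1}$ in which, for each $i$, the letters $u_i^{\pm1}$ occur at most $4N(g)/N(u_i)$ times. Moreover, $\Gamma/H$ is nilpotent of step at most $r$.
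\end{claim}
\begin{proof}
Every element of $B(\sigma)$ is approximated by $u_1,\ldots,u_r$. So we can successively write $g=w_1\cdots w_kg_k$, where $N(g_k)\leq 2^{-k}N(g)$ and the letters $u_i^{\pm1}$ occur at most $2^{2-k}N(g)/N(u_i)$ times in $w_k$. Since $N$ takes finitely many values on $B(\sigma)$, we eventually have $g_k\in H$. Summing the geometric series proves the first statement.

In particular, if $N(g)<N(u_j)/4$ then $g\in\Gamma_{j-1}$, since no letter $u_i^{\pm1}$ with $i\geq j$ can occur in $w$. By Claim \ref{cl:comm}, for all $j,k\leq r$ we have
\[
N([u_j,u_k])\leq\Lambda_1\sigma N(u_j)<N(u_j)/4,
\]
and so $[u_j,u_k]\in\Gamma_{j-1}$. By induction on $j$, each $\Gamma_j$ is normal in $\Gamma$, and $\Gamma_j/\Gamma_{j-1}$ is central in $\Gamma/\Gamma_{j-1}$ for $j\geq 1$.
\end{proof}

Let $Q$ be the preimage in $\Gamma$ of the nilprogression in $\Gamma/H$ with generators $u_iH$ and lengths $L_i=4\sigma/N(u_i)$. Then $Q$ is a coset nilprogression of rank and step at most $r\leq K^{O(1)}$. By Claim \ref{cl:expand} and the triangle inequality,
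\[
B(\sigma)\seq Q\seq B(4r\sigma)\seq B(1).
\]
Since $\sigma\geq K^{-O(1)}$, part $(a)$ of Theorem \ref{thm:main} follows from Claim \ref{cl:cover}. Part $(b)$ follows from Claim \ref{cl:folner}. Finally, summing the estimate in Claim \ref{cl:folner} over $g\in Q$ gives
\[
\sum_{z\in G}p(z)\,|Qz\backslash CC\inv|\leq|Q|/K.
\]
As $p$ is a probability measure, this proves $(c)$.\qed

\section{Discussion}\label{sec:remarks}

\subsection{Sets of small doubling}

Suppose $A$ is a nonempty finite subset of a group and $|A^2|\leq K|A|$. By a theorem of Tao \cite[Theorem 4.6]{TaoPSE}, $A$ is covered by $K^{O(1)}$ left translates of a $K^{O(1)}$-approximate subgroup of size at most $K^{O(1)}|A|$. Applying Theorem \ref{thm:main} to this approximate subgroup, we obtain an explicit form of Freiman's Theorem in all groups.

\begin{corollary}
Let $A$ be a nonempty finite subset of a group, with $|A^2|\leq K|A|$. Then $A$ is covered by $\exp(K^{O(1)})$ left translates of a coset nilprogression of rank and step at most $K^{O(1)}$ and of size at most $K^{O(1)}|A|$.
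\end{corollary}

\subsection{Gromov and Margulis}

The deductions in this subsection are those of \cite[Section 11]{BGT}, with the bounds kept explicit. They rely on two standard observations.

First, let $S$ be a symmetric generating set for $G$ containing $1$, and suppose $S^I$ is covered by $I$ left cosets of a subgroup $\Gamma$. Then $[G:\Gamma]\leq I$. Indeed, two consecutive terms of $\Gamma\seq S\Gamma\seq\cdots\seq S^I\Gamma$ must coincide, and these terms are then equal to $G$. Second, if $H$ is a finite normal subgroup of $\Gamma$ and $\Gamma/H$ is nilpotent, then the centralizer of $H$ is a nilpotent subgroup of finite index in $\Gamma$.

\begin{corollary}\label{cor:growth}
There is an absolute constant $c_0$ with the following property. Let $S$ be a finite symmetric generating set for a group $G$, with $1\in S$, and let $d\geq 1$. Suppose $|S^n|\leq n^d|S|$ for some $n\geq\exp(\exp(c_0d))$. Then $G$ has a subgroup $\Gamma$ of index at most $\exp(\exp(O(d)))$, with a finite normal subgroup $H\seq S^n$, such that $\Gamma/H$ is nilpotent with step and number of generators at most $\exp(O(d))$. In particular, $G$ is virtually nilpotent.
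\end{corollary}
\begin{proof}
Set $k=\lfloor(\log n)/10\rfloor$ and $m_j=5^j\lceil\sqrt n\rceil$. If $c_0$ is large, then $k\geq(\log n)/20$ and $8m_k\leq n$. The product of the ratios $|S^{m_{j+1}}|/|S^{m_j}|$, for $0\leq j<k$, is at most $n^d$. So for some $m=m_j$, we have $|S^{5m}|\leq K|S^m|$ with $K=e^{20d}$.

Let $X$ be a maximal subset of $S^{4m}$ such that the sets $xS^m$, for $x\in X$, are pairwise disjoint. Then $|X|\leq K$ and $S^{4m}\seq XS^{2m}$. So $A=S^{2m}$ is a $K$-approximate subgroup. Theorem \ref{thm:main}, with $C=A$, gives $\Gamma$ and $H\seq A^4\seq S^n$ such that $\Gamma/H$ is as required and $A$ is covered by $I\leq\exp(\exp(O(d)))$ left cosets of $\Gamma$. If $c_0$ is large then $I\leq\sqrt n\leq 2m$, and so $[G:\Gamma]\leq I$.
\end{proof}

Taking $d=c_0\inv\log\log n$ gives the statement in the introduction. In \cite{ST}, the hypotheses are $|S^n|\leq n^d$ and $n>\exp(\exp(c_0d^{c_0}))$. The threshold in Corollary \ref{cor:growth} was obtained for residually nilpotent groups in \cite{Toi2}.

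\begin{corollary}
For each $K\geq 2$, there is some $\epsilon\geq\exp(-K^{O(1)})$ with the following property. Let $(Y,\rho)$ be a metric space, and suppose the closed ball of radius $4$ about $y\in Y$ is covered by $K$ closed balls of radius $1$. Let $G$ act on $Y$ by isometries so that $\{g\in G:\rho(y,gy)\leq 2\}$ is finite. Then $\{g\in G:\rho(y,gy)\leq\epsilon\}$ generates a virtually nilpotent group.
\end{corollary}
\begin{proof}
Let $I\leq\exp(K^{O(1)})$ be an integer bounding the number of translates in Theorem \ref{thm:main}$(a)$, and set $\epsilon=2/I$. We may assume $G$ is generated by $S=\{g:\rho(y,gy)\leq\epsilon\}$. Let $A=\{g:\rho(y,gy)\leq 2\}$. Then $A^2y$ lies in the ball of radius $4$ about $y$. If $gy$ and $g'y$ lie in a common ball of radius $1$, then $g\inv g'\in A$. So $A$ is a $K$-approximate subgroup. Since $S^I\seq A$, Theorem \ref{thm:main} and the two observations above finish the proof.
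\end{proof}

For a complete Riemannian $n$-manifold with Ricci curvature at least $-(n-1)$, the Bishop--Gromov inequality allows $K=\exp(O(n))$. So in this setting, where virtual nilpotence for some $\epsilon=\epsilon(n)$ goes back to Kapovitch and Wilking \cite{KW}, one can take $\epsilon=\exp(-\exp(O(n)))$.

\subsection{The model-theoretic context}

Up to normalization, the measure $p$ in Claim \ref{cl:folner} is the function $\mu(C\cap xC)$ studied in \cite{Con}. It is a matrix coefficient of a unitary representation, and therefore stable. In \cite{Hru} and \cite{BGT}, a stabilizer theorem is used to produce a locally compact quotient of the group generated by an ultraproduct of approximate subgroups. That part of the argument has effective counterparts, due to Sanders \cite{SanBS} and to Croot and Sisask \cite{CS}. The difficulty is in the subsequent passage from a locally compact group to a Lie group.

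The usual proof of the Gleason--Yamabe Theorem (see \cite{TaoH5}) first shows by compactness that all sufficiently small subgroups generate a compact subgroup, and then applies the Peter--Weyl Theorem to that subgroup. In our proof, the measure $\chi$ takes over the first task. Indeed, the proof of \eqref{eq:N1} shows that if all powers of $g$ satisfy the conclusion of Claim \ref{cl:control}, then $g$ fixes $\chi$ exactly. The projection $P$ takes over the second task, and the spectral gap ensures that $g\mapsto PgP$ is close to a representation on elements that nearly fix $\chi$.

Extremal choices have a long history in the study of small doubling, notably in work of Hamidoune \cite{Ham} and Petridis \cite{Pet}, who optimize over sets. Functionals of the same form as $\cE$ also occur in aggregation--diffusion equations on Euclidean space (see, e.g., \cite{BDF}). What we use about the maximizer is the inequality \eqref{eq:reverse}, which has no additive error and so remains informative at arbitrarily small scales.

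\subsection{The bounds}

Theorem \ref{thm:main} does not subsume every refinement in \cite{BGT}. At the cost of an ineffective number of translates, and with $A^4$ replaced by a larger fixed power of $A$, the rank there can be taken to be $O(\log K)$. The nilprogressions in \cite{BGT} are also put into a normal form, which we have not done. Moreover, part $(c)$ concerns a translate of $Q$, so it parallels the version of F{\o}lner's Theorem in \cite{BBF} rather than the version for identity neighborhoods in \cite{Con}.

An example of Eberhard \cite{Ebe} shows that the number of translates in part $(a)$ cannot in general be polynomial in $K$. For abelian groups, Sanders \cite{SanBR} obtained $\exp(\log^{O(1)}K)$ (see also \cite{HKL,PRS} for recent work in $\mathbb{F}_2^n$). We do not know whether such a bound holds in all groups. In our argument, the exponential loss comes from Claim \ref{cl:cover}, where we approximate operators in norm in a space of dimension $K^{O(1)}$.

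\end{document}
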